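\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\hol}{\operatorname{hol}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Chaos forces energy drift in discrete Mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Variational integrators nearly conserve energy for exponentially long times. We show that chaos prevents them from doing so forever. Consider a mechanical system with two degrees of freedom whose potential is a polynomial of degree at least three with square-free leading form. Suppose that an interval of energies carries hyperbolic periodic orbits with transverse homoclinic orbits, and that their period and multiplier have nonzero derivatives. Then the St\"ormer--Verlet method, and every other symplectic splitting method, has an orbit whose energy crosses the whole interval, for every sufficiently small step. Neither the potential nor the method is perturbed, and the result applies to the H\'enon--Heiles system. The proof rests on a rigidity theorem for arbitrary analytic symplectic integrators: a barrier to drift lies in an analytic hypersurface whose characteristics the integrator follows exactly.
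\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Discrete variational principles are a standard source of numerical methods for mechanical systems \cite{MW}. Following Weinstein \cite{We}, Marrero, Mart\'{\i}n de Diego and Mart\'{\i}nez \cite{MMM} developed their geometry on an arbitrary Lie groupoid, and proved that the resulting evolution operators are symplectic. The practical interest of this property lies in long-time behavior. For an analytic Hamiltonian and a symplectic method with step $h$, the energy error of an orbit that stays in a fixed compact set remains small for a time $e^{c/h}$ \cite{BG,HL,HLW}. On numerical KAM tori it remains small forever \cite{DS}.

It is natural to ask whether the error remains small forever on all bounded orbits. Ge and Marsden \cite{GM} showed that, in the absence of further integrals, a symplectic method that conserves energy exactly is a reparametrization of the flow. This does not exclude a small bounded error. Discretization is known to split separatrices by exponentially small amounts \cite{FS,Ge}, but these effects need not accumulate. If they do, one has a form of Arnold diffusion.

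The closest earlier result is that of Gelfreich and Turaev \cite{GT}. Building on Moeckel \cite{Moe} and Le Calvez \cite{LC}, they identify the obstruction to diffusion near a horseshoe with a common invariant curve of several annulus maps, and they destroy it by a generic analytic perturbation. Other genericity results in the analytic category appear in \cite{CL} and in the recent preprint \cite{Gu}. Such results do not decide the question for a prescribed method and a prescribed Hamiltonian, where nothing may be perturbed. The usual Melnikov computation does not decide it either, because the effect is beyond all orders in $h$.

In this paper we settle the question for splitting methods and a large explicit class of chaotic systems with two degrees of freedom. We make no exponentially small computation. Instead, we show that the obstruction would have more complex analytic structure than the method allows. In particular,
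\begin{itemize}
\item[--] We prove a fixed-step counterpart of the Ge--Marsden theorem (Theorem \ref{rigid}). Near a horseshoe, an analytic symplectic integrator either has an energy drift independent of $h$, or follows exactly the characteristics of an analytic hypersurface.
\item[--] We exclude the second alternative for every splitting method, every small step and every entire potential with $|\Im q|^2\le C(1+|\nabla V(q)|)$ (Theorem \ref{main}). This is our main result. It covers all polynomials of degree at least three with square-free leading form.
\item[--] We deduce that the St\"ormer--Verlet method for the H\'enon--Heiles system has bounded orbit segments whose energy error does not tend to zero with the step (Corollary \ref{HH}).
\end{itemize}

The idea is as follows. Without drift, the numerical horseshoe contains an invariant family of Lipschitz curves, which replace the trajectories of one energy level. These curves are joined by strong stable and unstable manifolds, which are analytic. The two strong directions are not jointly integrable, and this transfers their analyticity to the curves. If the method is an entire map, the same mechanism continues the curves to all complex times. A growth estimate for the discrete Euler--Lagrange equations shows that this is impossible.

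Section 2 contains the definitions and the facts from hyperbolic dynamics that we use. In Section 3 we prove two results on functions defined along Cantor families of complex curves. The main theorems are stated and proved in Section 4, and Section 5 gives examples.

\section{Symplectic integrators and horseshoes}

\subsection{Integrators and energy drift}

Let $H$ be a real-analytic function on a real-analytic symplectic four-manifold $(M,\Omega)$, with flow $\phi^t$. A \emph{symplectic integrator} is a family of real symplectic maps $F_h$ such that each compact subset of $M$ has a complex neighborhood on which, for small $h>0$, $F_h$ is holomorphic and $F_h=\phi^h+O(h^2)$ uniformly.

Our main example is $M=T^*(\R^2/\LL)$, with $\LL$ a discrete subgroup, possibly trivial, and
\begin{equation}\label{mech}
H(q,p)=\tfrac12|p|^2+V(q).
\end{equation}
A \emph{splitting method} is a finite composition of maps
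\[
(q,p)\mapsto(q+\alpha_jhp,\,p),\qquad (q,p)\mapsto(q,\,p-\beta_jh\nabla V(q)),
\]
with fixed real coefficients and $\sum\alpha_j=\sum\beta_j=1$. There are such methods of every order \cite{HLW}. One of them is the St\"ormer--Verlet method, the Hamiltonian evolution operator of the discrete Lagrangian $|q'-q|^2/2h-h(V(q)+V(q'))/2$.

\begin{definition}
The potential $V$ is \emph{admissible} if it extends to an entire function with
\begin{equation}\label{growth}
|\Im q|^2\le C(1+|\nabla V(q)|),\qquad q\in\C^2 .
\end{equation}
\end{definition}

\begin{definition}\label{chaotic}
An interval $I=[E_1,E_2]$ is \emph{chaotic} if the following hold.
\begin{enumerate}
\item Each level $\{H=E\}$, $E\in I$, contains a hyperbolic periodic orbit $\gamma_E$ and a homoclinic orbit to it, transverse within the level. Both depend continuously on $E$.
\item The period of $\gamma_E$ satisfies $T'(E)\ne0$ on $I$.
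\item Either the unstable multiplier of $\gamma_E$ satisfies $\lambda'(E)\neq0$ on $I$, or $H$ has the form \eqref{mech} with $V$ a homogeneous polynomial of degree $d\ge3$ and $0\notin I$.
\end{enumerate}
\end{definition}

The functions $T$ and $\lambda$ are analytic. So, unless one of them is constant, conditions (2) and (3) remove only finitely many energies.

Fix a chaotic interval and an arbitrary relatively compact neighborhood $\mathcal U$ of the union of the orbits in (1).

\begin{definition}
$F_h$ \emph{drifts across $I$} if it has a finite orbit segment in $\mathcal U$ with one endpoint in $\{H<E_1\}$ and the other in $\{H>E_2\}$.
\end{definition}

Since the segment stays in $\mathcal U$, drift has nothing to do with numerical instability near infinity.

\subsection{The return map}

Let $J$ be a slightly larger chaotic interval with $I$ in its interior. Let $\sigma$ be the shift on $S=\{0,1\}^\Z$ and let $\bar0$ be the zero sequence. We write $\omega=(a,b)\in S$, where the \emph{past} $a$ consists of the entries of negative index and the \emph{future} $b$ of the others.

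The Smale--Birkhoff theorem provides an analytic transversal $\Pi$ with coordinates $w=(x,y,E)$, where $E=H\in J$, two disjoint boxes $B_0,B_1\subset\Pi$, and an analytic return time $\tau>0$ near $B=B_0\cup B_1$, with the following properties. The map $P(w)=\phi^{\tau(w)}(w)$ has on each level a horseshoe $\{w_\omega(E):\omega\in S\}$, with $Pw_\omega=w_{\sigma\omega}$ and $w_{\bar0}(E)\in\gamma_E$. The returning orbit segments lie in $\mathcal U$. The return need not be the first one. Put $\Phi_0(t,w)=\phi^t(w)$.

The next lemma is a flow box theorem of Lazutkin's type (compare \cite{Ge}).

\begin{lemma}
On the product of a fixed square $D=\{|\Re t|,|\Im t|<\rho\}$ and a fixed complex neighborhood of $\Pi$ there are real holomorphic maps $\Phi_h=\Phi_0+O(h)$ with $F_h\Phi_h(t,w)=\Phi_h(t+h,w)$.
\end{lemma}

\begin{proof}
We first solve $u(t+h)-u(t)=g(t)$ for bounded holomorphic $g$ on $D$. Let $\chi(\Re t)$ be smooth, equal to $0$ near the left side of $D$ and to $1$ near the right side. Then
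\[
u_0(t)=\sum_{k\ge1}(\chi g)(t-kh)-\sum_{k\ge0}((1-\chi)g)(t+kh)
\]
is a smooth solution, and $\bar\partial u_0=\sum_{k\in\Z}(g\bar\partial\chi)(t+kh)$ is $h$-periodic. Both are $O(\|g\|/h)$. Subtract from $u_0$ the convolution, over a period rectangle, of $\bar\partial u_0$ with $h^{-1}\cot(\pi t/h)$. This kernel has bounded $L^1$ norm there. We obtain a linear solution operator on bounded holomorphic functions, of norm $O(1/h)$, which we symmetrize to make it real.

In the coordinates $\Phi_0$ we have $F_h(t,w)=(t+h,w)+h^2r_h(t,w)$ with $r_h$ bounded. For $\Phi_h=\Phi_0\circ(\mathrm{id}+\eta)$ the required equation is
\[
\eta(t+h,w)-\eta(t,w)=h^2r_h\bigl((t,w)+\eta(t,w)\bigr).
\]
The contraction principle gives a solution $\eta=O(h)$.
\end{proof}

For $t$ near $0$ and $w$ near $B$, choose an integer $n$ with $nh$ close to $\tau(w)$ and set
\[
R_h(t,w)=\Phi_h^{-1}F_h^n\Phi_h(t,w)-(nh,0).
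\]
This does not depend on $n$ and commutes with $t\mapsto t+h$. So it extends to the product of a fixed horizontal strip and a fixed complex neighborhood of $B$. There it converges uniformly to
\[
R_0(t,w)=(t-\tau(w),P(w)).
\]
It preserves the $h$-periodic symplectic form $\Omega_h=\Phi_h^*\Omega$, which converges to $\Omega_0=\Phi_0^*\Omega$. Modulo $h$, a real orbit segment of $R_h$ records successive returns of an orbit segment of $F_h$ in $\mathcal U$, and $H\circ\Phi_h=E+O(h)$.

\subsection{The invariant lamination}

Choose $e_1<e_1'<E_1$ and $e_2>E_2$ in the interior of $J$. By a cutoff in $E$, define a real map $\tilde R_h$ equal to $R_h$ near $\{e_1\le E\le e_2\}$ and to $R_0$ near $E\in\partial J$.

The surfaces $\{(t,w_\omega(E))\}$ form a normally hyperbolic lamination for $R_0$. Derivatives grow only linearly along the leaves, so all bunching conditions hold. The following standard facts therefore hold for small $h\geq0$; see \cite{HPS,PSW}, \cite[Theorem 2.17]{Ob} for the continuity of holonomies, and \cite{KL} for the linearization. One may reduce to a compact setting by taking $t$ modulo a multiple of $h$ close to $1$. All constants, including $\kappa\in(0,1)$, are independent of $h$. All objects are $h$-periodic and converge uniformly to those of $R_0$.

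\begin{itemize}
\item[(L1)] There are $C^2$ graphs $A_\omega$ over $(t,E)\in\R\times J$, continuous in $\omega$, with $\tilde R_hA_\omega=A_{\sigma\omega}$. On their union there is a H\"older invariant splitting $\R e^u\oplus\R e^s\oplus TA_\omega$, with $e^u,e^s$ unit vectors.
\item[(L2)] If $\omega$ and $\omega'$ have the same past, the strong unstable leaves define a $C^1$ diffeomorphism $\hol^u_{\omega\omega'}:A_\omega\to A_{\omega'}$. If they have the same future, the strong stable leaves define $\hol^s_{\omega\omega'}$. These \emph{holonomies} commute with the dynamics, are jointly H\"older in all variables, and converge in $C^1$ as $h\to0$. They move points by at most $C\kappa^n$ if $\omega,\omega'$ agree on $[-n,n]$. Using the dynamics, one defines them for all backward, respectively forward, asymptotic pairs.
\item[(L3)] If the orbit of $z\in A_\omega$ stays in $\{e_1\le E\le e_2\}$, then
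\[
K^u_z(s)=\lim_{n\to\infty}R_h^n\bigl(R_h^{-n}z+s\,DR_h^{-n}e^u(z)\bigr)
\]
is holomorphic on a fixed disc and H\"older in $z$. It parametrizes the strong unstable leaf, and $R_hK^u_z(s)=K^u_{R_hz}(\lambda^u(z)s)$, where $DR_he^u=\lambda^ue^u$. In the same way one has $K^s_z$ and $\lambda^s$.
\end{itemize}

For $\omega'$ near $\omega$ with the same past, define $s^u(z,\omega')$ by $\hol^u_{\omega\omega'}z=K^u_z(s^u(z,\omega'))$, and define $s^s$ similarly. If two futures first differ at the index $n$, the distance between the corresponding points is comparable to the inverse of the unstable derivative of $R_h^n$. Hence the set of values $s^u(z,\omega')$ is \emph{uniformly perfect}: each annulus $\{cr\le|s-s_0|\le r\}$ centered at a point of the set, with $r$ less than its diameter, meets the set. The constant $c$ and a lower bound for the diameter are independent of $z$ and $h$. The same holds for $s^s$.

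\subsection{Temporal distance}

A \emph{quadrilateral} consists of four sequences $(a,b)$, $(a,b')$, $(a',b')$, $(a',b)$. For $h=0$, the composition of the four holonomies around it has the form $(t,E)\mapsto(t+\Delta(E),E)$. The function $\Delta$ is the temporal distance familiar from the theory of mixing \cite{Do}.

\begin{lemma}\label{temporal}
For each $E_0\in J$, every nonempty open subset of $S$ contains a quadrilateral with $\Delta(E_0)\ne0$.
\end{lemma}

\begin{proof}
A small quadrilateral determines a curvilinear rectangle in $\Pi\cap\{H=E\}$. Its signed area $\mathcal A(E)\neq0$ is the integral of a primitive of $\Omega_0$ around a loop made of four strong arcs and a flow segment of length $\Delta(E)$. Thus $\mathcal A'(E)$ is the integral around the loop of $\Omega_0$, evaluated on the $E$-variation and the tangent vector. On a strong unstable arc this invariant quantity vanishes, because under backward iteration the first vector grows at most linearly and the second decays exponentially. The same holds on stable arcs. Since $i_{\partial_t}\Omega_0=\pm dE$, we get $\mathcal A'=\pm\Delta$.

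In the homogeneous case, scaling gives $\mathcal A(E)=\mathcal A(E_0)(E/E_0)^{1/2+1/d}$, and we are done.

Otherwise, let the open set prescribe the entries in $[-N,N]$. Take any $b\ne b'$ allowed by it. Let $a$ vanish before $-N$, and let $a'$ differ from $a$ only at $-N-n$. A fixed backward iterate moves the rectangle, for large $n$, into the domain of Moser's normal form \cite{Mos} at $w_{\bar0}$,
\[
(\xi,\eta)\mapsto(\Lambda\xi,\eta/\Lambda),\qquad\Lambda=\Lambda(\xi\eta,E)=\lambda_P(E)+O(\xi\eta).
\]
Here $\lambda_P$ is a positive power of $\lambda$. The rectangle is now bounded by $\{\eta=0\}$, two fixed stable arcs, and the image under $n+\mathrm{const}$ iterates of a fixed arc transverse to $\{\xi=0\}$. Hence $\mathcal A=\lambda_P^{-n}(c(E)+o(1))$ with $c\neq0$, uniformly in a complex neighborhood of $E_0$. By Cauchy's estimate, $\mathcal A'/\mathcal A=-n\lambda_P'/\lambda_P+O(1)$, which is nonzero at $E_0$ for large $n$.
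\end{proof}

\section{Holomorphic functions on Cantor webs}

If $K\subset\C$ is uniformly perfect, $0\in K$ and $r<\operatorname{diam}K$, then $K\cap\{|s|\le r\}$ has logarithmic capacity at least $cr$ \cite{Po}. Applying this on successive annuli gives the usual two-constants estimate: if $v$ is subharmonic on $|s|<r$, with $v\le m_1$ there and $v\le m_0\le m_1$ on $K$, then
\begin{equation}\label{two}
v(s)\le m_0+C(m_1-m_0)(|s|/r)^\beta .
\end{equation}
The constants $C,\beta>0$ depend only on the constant of uniform perfectness. In particular, a holomorphic function bounded by $M_1$ on the disc and by $M_0\le M_1$ on $K$ is bounded by $M_0^{1-\epsilon}M_1^\epsilon$ on a smaller disc, whose radius depends on $\epsilon$ but not on the function.

\begin{definition}
A \emph{$\delta$-web with constant $A$} consists of horizontal graphs $Y=f_a(X)$ and vertical graphs $X=g_b(Y)$, holomorphic near the closed unit disc and indexed continuously and injectively by compact sets, such that on that disc
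\begin{equation}\label{dist}
A^{-1}|f_a(0)-f_{a'}(0)|\le|f_a(X)-f_{a'}(X)|\le A|f_a(0)-f_{a'}(0)|,
\end{equation}
$|f_a|\le\delta$, and the set $\{f_a(0)\}$ has capacity at least $\delta/A$. The same conditions are imposed on the $g_b$.
\end{definition}

In this section $C$ depends only on $A$, and $\delta$ is small in terms of $A$. Each horizontal graph then meets each vertical graph once, transversally.

The first result is a form of Hartogs' theorem. For straight graphs it follows from Siciak's cross theorem \cite{Si}. For foliations, related results are due to Journ\'e \cite{Jo} and de la Llave \cite{Ll}.

\begin{theorem}\label{hartogs}
Let $u$ be a function on the union of the graphs of a $\delta$-web, holomorphic on each graph, with $|u|\le1$. There is a holomorphic function $U$ on $\{|X|,|Y|<2\delta\}$, with $|U|\le C$, which agrees there with $u$.
\end{theorem}

\begin{proof}
Choose $f_1,\dots,f_n$ whose values at $0$ are Fekete points of $\{f_a(0)\}$, and choose $g_1,\dots,g_n$ likewise. The extremal property of Fekete points and \eqref{dist} give $\prod_{k\ne i}|f_i-f_k|\ge(\delta/A^2)^{n-1}$. So the Lagrange polynomials
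\[
\ell_i(X,Y)=\prod_{k\ne i}\frac{Y-f_k(X)}{f_i(X)-f_k(X)},\qquad
m_j(X,Y)=\prod_{k\ne j}\frac{X-g_k(Y)}{g_j(Y)-g_k(Y)}
\]
are bounded by $C^n$ for $|Y|\le2\delta$ and for $|X|\le2\delta$, respectively. Put $u_i(X)=u(X,f_i(X))$ and $U_n=\sum_{i=1}^nu_i\ell_i$.

Let $f_0$ be any other horizontal graph. Put $W=\prod_{i=0}^n(Y-f_i(X))$ and $d=\prod_{i\ge1}|f_0(0)-f_i(0)|\le(2\delta)^n$. Then
\begin{equation}\label{err}
u_0-U_n(\cdot,f_0)=e\prod_{i\ge1}(f_0-f_i),\qquad e(X)=\sum_{i=0}^n\frac{u_i(X)}{W_Y(X,f_i(X))},
\end{equation}
and each term of $e$ is bounded by $C^n/d$. For $|X_0|\le2\delta$, write $e(X_0)$ as a Cauchy integral over $|X|=1$. In its $i$-th term insert, with $Y=f_i(X)$, the interpolation identity
\[
\frac1{X-X_0}=\sum_{j=1}^n\frac{m_j(X_0,Y)}{X-g_j(Y)}+\frac1{X-X_0}\prod_{j=1}^n\frac{X_0-g_j(Y)}{X-g_j(Y)} .
\]
The last term contributes at most $(C\delta)^n/d$. The $j$-th term contributes the sum over $i$ of the values of
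\[
\frac{u\;m_j(X_0,Y)}{W_Y\,(1-f_i'g_j')}
\]
at the crossing of the $i$-th horizontal and $j$-th vertical graphs. These are also the residues of an integral along that vertical graph. Their sum is
\[
\frac1{2\pi i}\oint_{|Y|=1}\frac{u(g_j(Y),Y)\,m_j(X_0,Y)}{W(g_j(Y),Y)}\,dY,
\]
which is bounded by $C^n$, because $|W|\ge(1-\delta)^{n+1}$ on the contour. Thus $|e(X_0)|\le C^n+(C\delta)^n/d$. By \eqref{err}, $|u-U_n|\le(C\delta)^n$ on all horizontal graphs over $|X|\le2\delta$.

The difference $U_{n+1}-U_n$ has degree at most $n$ in $Y$. Interpolating it at the nodes of $U_{n+1}$, we find that it is $O((C\delta)^n)$ on the $2\delta$-bidisc. If $C\delta<1/2$, the sequence converges to a bounded function $U$, equal to $u$ on horizontal graphs. On each vertical graph $U=u$ at infinitely many crossings, and hence identically.
\end{proof}

\begin{theorem}\label{psh}
Let $v$ be plurisubharmonic near the closed unit bidisc and harmonic on each graph of a $\delta$-web. Then $v$ is pluriharmonic on $\{|X|,|Y|<2\delta\}$.
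\end{theorem}

\begin{proof}
Let $\mu,\mu'$ be the equilibrium measures of $\{f_a(0)\}$ and $\{g_b(0)\}$, and put
\[
G=\int\log|Y-f_a(X)|\,d\mu(a)+\int\log|X-g_b(Y)|\,d\mu'(b).
\]
If $f_{a_0}(X)$ is a value closest to $Y$, then $|Y-f_a(X)|\ge|f_{a_0}(0)-f_a(0)|/2A$. By Frostman's theorem, each integral is therefore at least $\log\delta-C$. So $G$ is bounded and plurisubharmonic. Moreover $G\ge\log\delta-C$ near the boundary of the unit bidisc, whereas $G\le2\log3\delta$ on the $2\delta$-bidisc.

The current $dd^cG$ is an average of currents of integration on the graphs. Hence $dd^cv\wedge dd^cG=0$ in the sense of \cite{BT}. For small $\delta$, the function
\[
G'=\max\bigl(G,\;2\log3\delta+1+|X|^2+|Y|^2\bigr)
\]
equals $G$ near the boundary. By Stokes' theorem, the positive measure $dd^cv\wedge dd^cG'$ has mass zero. On the $2\delta$-bidisc this measure is the trace of the positive current $dd^cv$, so $dd^cv=0$ there.
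\end{proof}

\section{Energy drift}

We can now state the main results.

\begin{theorem}\label{rigid}
Let $I$ be a chaotic interval and $F_h$ a symplectic integrator. For every sufficiently small $h$, at least one of the following holds.
\begin{enumerate}
\item $F_h$ drifts across $I$.
\item There is a real-analytic embedding $Q:(-r,r)\times\mathcal O\to M$, with $r>h$ and $\mathcal O\subset\R^2$ open and nonempty, such that the curves $Q(\cdot,\x)$ are the characteristics of its image and $F_hQ(t,\x)=Q(t+h,\x)$.
\end{enumerate}
\end{theorem}

The hypersurface in (2) is close to a neighborhood of the horseshoe in one energy level and is locally invariant under the return map; see \eqref{skew}.

\begin{theorem}\label{main}
Let $H=\frac12|p|^2+V(q)$ with $V$ admissible, and let $I$ be a chaotic interval. For every splitting method there is $h_0>0$ such that $F_h$ drifts across $I$ for all $0<h<h_0$.
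\end{theorem}

Throughout this section, $h$ runs through a sequence tending to zero for which $F_h$ does not drift across $I$. We pass to subsequences freely. It suffices to establish (2) along a subsequence and, for splitting methods, to reach a contradiction.

\subsection{Barriers}

The following reduction is in the spirit of \cite{Moe,LC,GT}. We use Brin's recurrence argument \cite{Br} to treat all itineraries at once.

\begin{proposition}\label{barrier}
There are $h$-periodic, uniformly Lipschitz graphs $\Gamma_\omega\subset A_\omega\cap\{e_1\le E\le e_2\}$ over the $t$-axis, which are permuted by $R_h$ and by all holonomies. Along a subsequence, $\Gamma_\omega\to\R\times\{w_\omega(E_0)\}$ uniformly, for some $E_0\in J$.
\end{proposition}

\begin{proof}
Work modulo $h$ on the compact set $\bigcup A_\omega$. Give it the finite measure obtained by integrating the areas $|\Omega_h|$ of the leaves against the Bernoulli measure. This measure has full support. The map $\tilde R_h$ preserves null sets, and preserves the measure where it equals $R_h$.

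For $e_1<e<e_1'$ let $U_e$ be the union of the $\tilde R_h$-orbits that meet $\{E<e\}$. It is open and invariant. Since there is no drift, $U_e\subset\{E<e_2\}$. Consider the set of points of $\{E<e\}$ which never return to $\{E<e\}$. Its forward images are disjoint and lie in $\{e\le E<e_2\}$. They have equal measure, so they are null. The same holds backward. Thus a dense set of points of $U_e$ visits $\{E<e\}$ infinitely often in both directions. Their holonomy images lie in $U_{e'}$ for every $e'>e$. By continuity, the compact set
\[
\mathcal C=\bigcap_{e_1<e<e_1'}\overline{U_e}
\]
is invariant under the dynamics and the holonomies. Also $\{E\le e_1\}\subset\mathcal C\subset\{E\le e_2\}$.

Remove from $A_\omega$ the component of $\mathcal C\cap A_\omega$ containing the lower boundary. The component of the remainder containing the upper boundary is an annulus. Let $\Gamma_\omega$ be its frontier. These sets are permuted as required.

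On $A_{\bar0}$ the map is $C^1$-close to $(t,E)\mapsto(t-kT(E),E)$ for a fixed $k\geq1$. Near $\{e_1\le E\le e_2\}$ it is an area-preserving twist map, and it is exact because the upper annulus is invariant. By cutting off a generating function we may extend it from this zone to an area-preserving twist map of the cylinder. Birkhoff's theorem \cite{He,Ma} says that, for such a map, an invariant open annulus which contains one end and omits a neighborhood of the other has a Lipschitz graph as frontier. So $\Gamma_{\bar0}$ is a Lipschitz graph.

The usual bound for its slope, applied to the $n$-th iterate, gives $|dE/dt|\le C/n$ for each fixed $n$ and small $h$. Hence the slope tends to zero, and a subsequence of these graphs converges to a level $E=E_0$. Every $\Gamma_\omega$ is the image of $\Gamma_{\bar0}$ under two holonomies, so (L2) gives the remaining assertions.
\end{proof}

\subsection{Complex curves through a barrier}

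\begin{lemma}\label{affine}
Let $\omega',\omega''\ne\omega$ be close to $\omega$ and have the same past. The ratio $s^u(z,\omega')/s^u(z,\omega'')$ does not depend on $z\in\Gamma_\omega$. The same holds in the stable direction.
\end{lemma}

\begin{proof}
Write $\omega=(a,b)$ and $\omega'=(a,b')$, and take $a'\ne a$ close to $a$. From $z$ we can reach $\Gamma_{(a',b')}$ by an unstable arc followed by a stable arc, or in the opposite order. Join the two endpoints along $\Gamma_{(a',b')}$. Let $\mathcal A(a',b')$ be the integral of a primitive of $\Omega_h$ around the resulting loop. Here $t\in\R$, so such a primitive exists, and these integrals are invariant under $R_h$.

This number does not depend on $z$. Indeed, two such loops differ by the boundaries of four strips. Each strip is bounded by an arc of some $\Gamma$, its holonomy image, and two strong arcs. Under $n$ iterations in the appropriate direction, the width of a strip is $O(\kappa^n)$ and its length is $O((1+o(1))^n)$, where $o(1)$ refers to $h\to0$. So the integral around each strip is zero.

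Now fix $z$ and let $a'\to a$. Iterate backward until the two sides issuing from $z$ have comparable length $d$; then $d\to0$. The chords of the five sides add up to zero, and their directions approach the three summands in (L1). It follows that opposite strong sides agree up to $o(d)$ and that the closing chord is $o(d)$. Since $\Gamma_{(a',b')}$ is a Lipschitz graph, the closing arc also has length $o(d)$. The loop is therefore asymptotically a parallelogram. Returning to time zero by (L3), we obtain
\[
\mathcal A(a',b')=\Omega_h(e^u(z),e^s(z))\;s^u(z,\omega')\;s^s(z,(a',b))\,(1+o(1)).
\]
The first factor is bounded away from zero. If $\omega''=(a,b'')$, the ratio in the statement is thus the limit of $\mathcal A(a',b')/\mathcal A(a',b'')$.
\end{proof}

Let $z(t)$ be the point of $\Gamma_\omega$ over $t$. By the lemma, $\nu(t)=s^u(z(t),\omega')/s^u(z(0),\omega')$ is independent of $\omega'$. It is $h$-periodic and tends uniformly to $1$ as $h\to0$. Put
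\[
k^u_\omega(t,s)=K^u_{z(t)}(\nu(t)s).
\]
This family of curves is holomorphic in $s$, and it contains the nearby barrier curves:
\begin{equation}\label{family}
k^u_\omega(t,s)=\hol^u_{\omega\omega'}z(t)\qquad\text{for } s=s^u(z(0),\omega').
\end{equation}
For these values of $s$ the curve is uniformly Lipschitz in $t$. Apply \eqref{two} to $k^u_\omega(t,\cdot)-k^u_\omega(t',\cdot)$. On a fixed disc in $s$ we get
\begin{equation}\label{holder}
|k^u_\omega(t,s)-k^u_\omega(t',s)|\le C|t-t'|^{3/4},\qquad t,t'\in[0,h].
\end{equation}
As $h\to0$, $k^u_\omega(0,s)$ converges to the strong unstable curve of $R_0$ through $(0,w_\omega(E_0))$. Denote the $t$-component of this limit by $\tau^u_\omega(s)$. Define $k^s_\omega$ and $\tau^s_\omega$ in the same way.

Call a function $u$ on $S$ \emph{leafwise holomorphic} if for each $\omega$ there is a holomorphic function $u^u_\omega$ on this fixed disc with $u(\omega')=u^u_\omega(s^u(z(0),\omega'))$, and similarly in the stable direction.

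Let $\psi(t,w)$ be entire and $h$-periodic in $t$. Its average over one period,
\[
\langle\psi\rangle(\omega)=\frac1h\int_{\Gamma_\omega/h\Z}\psi\,dt,
\]
is leafwise holomorphic. Indeed, by \eqref{holder} the form $\psi\,dt$ can be integrated along $k^u_\omega(\cdot,s)$ in the sense of Young \cite{Yo}. The Riemann sums are holomorphic in $s$ and converge uniformly, and \eqref{family} gives the required values. Young's inequality also gives
\begin{equation}\label{young}
|\langle\psi\rangle^u_\omega(s)-\psi(k^u_\omega(0,s))|\le Ch^{1/2}\sup|D\psi|,
\end{equation}
with the supremum taken over a ball of radius $Ch^{3/4}$ about $k^u_\omega(0,s)$.

\subsection{The web of a barrier}

Define $\x(\omega)=(\langle x\rangle(\omega),\langle y\rangle(\omega))\in\R^2$. This map converges to the parametrization of the horseshoe $\Lambda_0\subset\R^2$ of $P$ at the energy $E_0$. By \eqref{young}, the holomorphic discs $\x^u_\omega$ and $\x^s_\omega$ converge to the complex local unstable and stable manifolds of $\Lambda_0$.

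Fix $\omega_*=(a_*,b_*)$. Choose real holomorphic coordinates $(X,Y)$, of uniform size, whose axes are the two discs through $\x(\omega_*)$. For $a$ near $a_*$ and $b$ near $b_*$, the discs $\x^u_{(a,b_*)}$ and $\x^s_{(a_*,b)}$ are graphs $Y=f_a(X)$ and $X=g_b(Y)$. They cross at $\x(a,b)$.

\begin{lemma}
These graphs satisfy \eqref{dist} on a disc about $0$, with radius and constant independent of $h$ and $\omega_*$.
\end{lemma}

\begin{proof}
Let $a'$ first differ from $a$ at the index $-n$. For $j_0\le j\le n$, with $j_0$ fixed, choose $a_j$ first differing from $a$ at $-j$, with $a_n=a'$. Put $D_j=f_{a_j}-f_a$. Fix $z\in\Gamma_{(a,b_*)}$, let $z_b\in\Gamma_{(a,b)}$ be its unstable holonomy image, and put
\[
d_j(b)=s^s(z_b,(a_j,b)),\qquad d_j=d_j(b_*).
\]
By (L3), $d_j(b)$ is the product of $\lambda^s(R_h^{-k}z_b)$ over $1\le k\le j-j_0$, times a H\"older function of $R_h^{j_0-j}z_b$ that is bounded away from zero. The backward orbits of $z_b$ and $z$ converge exponentially. Increasing $\kappa<1$ if necessary, we obtain
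\[
C^{-j}\le|d_j|\le C\kappa^j,\qquad d_j(b)/d_j=J_b+O(\kappa^j),
\]
with $J_b$ bounded and independent of $j$.

By Lemma \ref{affine}, $\x(a_j,b)$ is the point of the disc $\x^s_{(a,b)}$ with parameter $d_j(b)$ times a factor close to $1$ and independent of $j$. This disc is transverse to $Y=f_a(X)$. So, at the $X$-coordinate of $\x(a_j,b)$,
\[
D_j=c_b\,d_j(b)+O(d_j^2),\qquad C^{-1}\le|c_b|\le C .
\]
As $b$ varies, these coordinates form a uniformly perfect set containing $0$. By \eqref{two} and Cauchy's estimate, $D_j'=O(|d_j|^{1/2})$ on a fixed disc. We may therefore move the evaluation point by $O(d_j)$, and conclude that at the $X$-coordinate of $\x(a,b)$
\[
D_j/d_j=c_bJ_b+O(\kappa^{j/2}).
\]
Thus $D_{j+1}/d_{j+1}-D_j/d_j$ is $O(\kappa^{j/2})$ on a uniformly perfect set and $O(C^j)$ on the disc. By \eqref{two}, it is $O(\kappa^{j/4})$ on a smaller fixed disc. Summing over $j$ gives $|D_n|\le C|d_n|$ there. Finally $|D_n(0)|\ge|d_n|/C$, so Cauchy's estimate gives \eqref{dist} on a still smaller disc. The vertical graphs are treated in the same way.
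\end{proof}

The sets $\{f_a(0)\}$ and $\{g_b(0)\}$ are uniformly perfect, and $f_{a_*}=g_{b_*}=0$. Hence, after any sufficiently small bidisc is dilated to unit size, the graphs that pass sufficiently close to the origin form a $\delta$-web. Its constant is independent of $\delta$, $h$ and $\omega_*$. By passing to the limit, this also holds for $h=0$.

The identity principle, applied twice, shows that a holomorphic germ at $\x(\omega)$ which vanishes on $\x(S)$ is zero. We call this the \emph{uniqueness property}. It allows us to glue the local extensions given by Theorem \ref{hartogs}, and we obtain the following.

\begin{corollary}\label{extend}
There is a fixed complex neighborhood $\N$ of $\Lambda_0$ such that every bounded leafwise holomorphic function $u$ is of the form $U\circ\x$, with $U$ holomorphic on $\N$. Moreover $U$ agrees with $u^{u}_\omega,u^s_\omega$ on fixed subdiscs, and $|U|\le C\sup_\omega\max(\|u^u_\omega\|_\infty,\|u^s_\omega\|_\infty)$.
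\end{corollary}

We write $u$ also for $U$. The second consequence holds for small $h$ and for $h=0$.

\begin{corollary}\label{closing}
For each small $r>0$ there is $r'>0$, independent of $h$ and $\omega_*$, with the following property. Let $v$ be plurisubharmonic on the ball of radius $r$ about $\x(\omega_*)$, with $v(\x(\omega_*))\ge0$. Suppose that each nearby stable or unstable disc carries a holomorphic function $\vartheta$, real at real points, with $v\le\Im\vartheta$ on that disc within the ball. Then the increments of these functions along the four sides of any quadrilateral within distance $r'$ of $\x(\omega_*)$ add up to zero.
\end{corollary}

\begin{proof}
Take a $\delta$-web in a bidisc inside the ball. On the horizontal axis, $v-\Im\vartheta$ is subharmonic, nonpositive and zero at the origin, so it vanishes. Hence $v=0$ where this axis crosses the vertical graphs. The same argument gives $v=\Im\vartheta$ on every vertical graph, and then on every horizontal graph. By Theorem \ref{psh}, $v=\Im g$ near the origin with $g$ holomorphic. On each graph $g-\vartheta$ is constant, and the increments of $g$ around a quadrilateral add up to zero.
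\end{proof}

\subsection{Analyticity of barriers}

\begin{proposition}\label{decay}
Let $\epsilon_h\to0$. There are $c>0$ and a fixed neighborhood $\N$ of $\Lambda_0$ such that the following holds for small $h$. If $\xi\ge1/h$ and $u$ is leafwise holomorphic, with
\begin{equation}\label{bound}
|u^u_\omega|\le e^{\xi(\Im\tau^u_\omega+\epsilon_h)},\qquad|u^s_\omega|\le e^{\xi(\Im\tau^s_\omega+\epsilon_h)}\qquad\text{for all }\omega,
\end{equation}
then $|u|\le e^{-c\xi}$ on $\N$.
\end{proposition}

\begin{proof}
Otherwise there are $h_j\to0$, pairs $(u_j,\xi_j)$ and points $\x_j\to\x_*\in\Lambda_0$ such that $v_j=\xi_j^{-1}\log|u_j|$ satisfies $\liminf v_j(\x_j)\ge0$. By Corollary \ref{extend}, the $v_j$ are plurisubharmonic and uniformly bounded above on a ball about $\x_*$. A subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $v$, and Hartogs' lemma gives $v(\x_*)\ge0$.

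We claim that $v\le\Im\tau^u$ on the unstable discs of $\Lambda_0$ near $\x_*$. Take a point of one of them, let $m$ be the value of $\Im\tau^u$ there, and let $\eta>0$. For large $j$, \eqref{bound} gives $v_j\le m+\eta$ on the horizontal graphs in a fixed neighborhood of this point. These graphs cut each line $X=\mathrm{const}$ in a uniformly perfect set. By \eqref{two} on these lines, $v_j\le m+2\eta$ on a smaller neighborhood independent of $j$. So $v\le m+2\eta$ there, which proves the claim. Likewise $v\le\Im\tau^s$ on stable discs.

By Corollary \ref{closing} with $h=0$, all quadrilaterals near $\x_*$ have $\Delta(E_0)=0$. This contradicts Lemma \ref{temporal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The Fourier coefficients of the graph $\Gamma_\omega$ are
\[
Z_k(\omega)=\langle w\,e^{-2\pi ikt/h}\rangle(\omega).
\]
For $k\ge1$, \eqref{young} shows that their components satisfy \eqref{bound} with $\xi=2\pi k/h$ and some $\epsilon_h\to0$ independent of $k$. Hence $|Z_k|\le Ce^{-2\pi c|k|/h}$ on $\N$ for $k\geq1$, and for $k\le-1$ by conjugation. Also $Z_0(\x)\to(\x,E_0)$, by Corollary \ref{extend}. Therefore
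\[
\Psi(t,\x)=\Bigl(t,\ \sum_kZ_k(\x)e^{2\pi ikt/h}\Bigr)
\]
is holomorphic on $\{|\Im t|<c/2\}\times\N$, converges to $(t,\x,E_0)$, and parametrizes $\Gamma_\omega$ for $\x=\x(\omega)$. After the domain is shrunk by a fixed amount, it is an embedding.

Since $R_h\Gamma_\omega=\Gamma_{\sigma\omega}$, the uniqueness property shows that, near the barrier, $R_h$ preserves the image of $\Psi$ and its foliation by $t$-curves. Thus, on a fixed smaller domain,
\begin{equation}\label{skew}
R_h\Psi(t,\x)=\Psi(G_h(t,\x),P_h(\x)),\qquad G_h\to t-\tau,\quad P_h\to P,
\end{equation}
with $\tau$ and $P$ taken at the energy $E_0$.

At a point of $\Gamma_\omega$, other barrier points accumulate along both strong leaves. So the tangent space of the hypersurface is spanned by $e^u$, $e^s$ and $\partial_t\Psi\in TA_\omega$. Comparison of growth rates shows that $TA_\omega$ is $\Omega_h$-orthogonal to $e^u$ and $e^s$. Hence $i_{\partial_t}\Psi^*\Omega_h$ vanishes over $\x(S)$, and therefore everywhere. The map $Q=\Phi_h\circ\Psi$ has the properties in (2).
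\end{proof}

\subsection{Complex orbits of splitting methods}

From now on $F=F_h$ is a splitting method and $V$ is admissible. Then $F$ is a holomorphic automorphism of $M_\C=(\C^2/\LL)\times\C^2$, which we regard as a closed submanifold of some $\C^m$. The relation $\Phi_h(t+h,w)=F\Phi_h(t,w)$ extends $\Phi_h$ to a horizontal strip, and then
\begin{equation}\label{deck}
\Phi_h\circ R_h=\Phi_h .
\end{equation}

\begin{lemma}\label{entire}
\begin{enumerate}
\item $F$ has at most countably many periodic points in $M_\C$.
\item An entire curve $\zeta:\C\to M_\C$ with a nonzero real period and $\zeta(t+h)=F\zeta(t)$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
After merging adjacent stages and conjugating by a partial composition, we may assume that the two types of stage alternate and all coefficients are nonzero. The successive positions along an orbit determine the momenta and satisfy the discrete Euler--Lagrange equations
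\[
\frac{q_{j+1}-q_j}{\alpha_j}-\frac{q_j-q_{j-1}}{\alpha_{j-1}}=-h^2\beta_j\nabla V(q_j).
\]
By \eqref{growth}, with constants now depending on $h$,
\begin{equation}\label{im}
|\Im q_j|^2\le C(1+|q_{j+1}-q_j|+|q_j-q_{j-1}|).
\end{equation}

(1) Fix $l\in\LL$ and a multiple $n$ of the number of stages. The solutions with $q_{j+n}=q_j+l$ form a closed analytic set of vectors $\mathbf q\in\C^{2n}$, on which $|\Im\mathbf q|^2\le C(1+|\mathbf q|)$. On this set the pluriharmonic function $\Re(\mathbf q\cdot\mathbf q)=|\mathbf q|^2-2|\Im\mathbf q|^2$ tends to $+\infty$ at infinity. It attains a minimum on each irreducible component, so it is constant there. Each component is thus compact, and hence a point.

(2) The positions along $\zeta$ have the form $q_j(t)=ct+c_j+u_j(t)$, with $c$ real and $u_j$ periodic of mean zero. Let $N(y)$ be the sum, over the stages of one step, of the $L^2$ norms of the $u_j$ over a period of the line $\Im t=y$. By \eqref{im}, $\sum\|\Im q_j\|^2\le C(1+N(y))$. As $y\to\pm\infty$, the Fourier modes of $u_j$ of one sign stay bounded. The sum of the other modes has real and imaginary parts of equal norm. Thus $N(y)^2\le C(1+N(y))$, so $N$ is bounded and $u_j=0$. Then \eqref{im} shows that $cy$ is bounded, so $c=0$.
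\end{proof}

The next lemma adapts Ushiki's argument on saddle connections \cite{Us} so as to allow parabolic points.

\begin{lemma}\label{noper}
If $\sigma^n\omega=\omega$ with $n\ge1$, then $R_h^n$ has no fixed point on the circle $\Gamma_\omega/h\Z$.
\end{lemma}

\begin{proof}
The curve $\zeta(t)=\Phi_h\Psi(t,\x(\omega))$ is an analytic immersion of $\R$. In the coordinate $t$, $R_h^n$ is an increasing analytic diffeomorphism $g$ that commutes with $t\mapsto t+h$. We have $g(t)<t$, and $\zeta\circ g=\zeta$ by \eqref{deck}. If the lemma fails, $G=g+Nh$ has fixed points for some $N\ge1$, and $F^N\zeta=\zeta G$. By Lemma \ref{entire}, $G\ne\mathrm{id}$. So there are adjacent fixed points $t_-,t_+$ such that $G$ moves the points between them from $t_-$ to $t_+$.

Use Koenigs or Fatou coordinates at $t_\pm$ \cite{Mi}, compose their inverses with $\zeta$, and extend by the automorphism $F^N$. We obtain injective holomorphic maps $\zeta_\pm:S_\pm\to M_\C$ with $\zeta_\pm T_\pm=F^N\zeta_\pm$, whose images contain the arc of $\zeta$ between $t_-$ and $t_+$. There are two cases at each endpoint.
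\begin{itemize}
\item[--] If $G'(t_\pm)\ne1$, then $S_\pm=\C^*$, $T_\pm$ is multiplication by $G'(t_\pm)$, and $\zeta_\pm$ is bounded near $0$.
\item[--] If $G'(t_\pm)=1$, then $S_\pm=\C$, $T_\pm(s)=s+1$, and $\zeta_\pm$ is bounded on a sector $\{\pm\Re s>C-|\Im s|\}$.
\end{itemize}

The analytic set $\{\zeta_-(s)=\zeta_+(s')\}\subset S_-\times S_+$ has a nonempty one-dimensional part, and both projections are injective on it. This part is therefore the graph of an injective holomorphic function $f$ on an open set $O\subset S_-$, with $fT_-=T_+f$. The graph is closed, so $f$ leaves every compact subset of $S_+$ at boundary points of $O$ in $S_-$. Let $\chi(s)=s$ if $S_+=\C$, and $\chi(s)=s+1/s$ otherwise. Near such a boundary point, $1/\chi(f)$ extended by zero is continuous, and so it is holomorphic by Rad\'o's theorem. Hence $S_-\setminus O$ is discrete.

An injective holomorphic function has no isolated essential singularity, so $f$ extends to a M\"obius map conjugating $T_-$ to $T_+$. Either both endpoints are hyperbolic and $f(s)=c/s$, or both are parabolic and $f(s)=s+c$. In each case $\zeta_-=\zeta_+f$ is bounded on $S_-$. It is then constant, a contradiction.
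\end{proof}

\subsection{An invariant time}

\begin{lemma}\label{measure}
There are probability measures $m_\omega$ on the circles $\Gamma_\omega/h\Z$ which are permuted by $R_h$ and by the holonomies.
\end{lemma}

\begin{proof}
By Lemma \ref{noper} and Denjoy's theorem, $D=R_h|\Gamma_{\bar0}$ is conjugate to an irrational rotation of $\R/\Z$, say by $\varrho$. Let $m$ be its invariant probability. For $\omega$ with finitely many nonzero entries, put $Y=\hol^s_{\omega\bar0}\hol^u_{\bar0\omega}$. We claim that $Y$ preserves $m$.

Let $g_n$ be the map $R_h^{2n}$ on the circle whose itinerary repeats the word $\omega_{-n}\dots\omega_{n-1}$. Identify all circles by the coordinate $t$. Then $g_n-D^nYD^n\to0$ uniformly. Indeed,
\[
D^nYD^n=\hol^s_{\sigma^n\omega,\bar0}\circ R_h^{2n}\circ\hol^u_{\bar0,\sigma^{-n}\omega}.
\]
The outer factors are $O(\kappa^n)$-close to the identity, and each of the $2n$ middle factors is $O(\kappa^n)$-close to the corresponding factor of $g_n$. By \eqref{skew}, these errors are amplified at most by $(1+o(1))^{2n}$, where $o(1)$ refers to $h\to0$.

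In the rotation coordinate, the displacement of $D^nYD^n$ at $s$ is
\[
2n\varrho+(Y-\mathrm{id})(s+n\varrho).
\]
If $Y-\mathrm{id}$ is not constant, choose an interior point $c$ of its range, and let $n\to\infty$ with $2n\varrho+c\to0$ modulo $1$. The displacement of $g_n$ then takes values on both sides of an integer. So $g_n$ has a fixed point, contrary to Lemma \ref{noper}. Thus $Y$ is a rotation, and the claim follows.

For these $\omega$ set $m_\omega=(\hol^u_{\bar0\omega})_*m=(\hol^s_{\bar0\omega})_*m$. This family has the required invariance. It is also obtained by transporting $m$ along $\bar0\to(0,b)\to(a,b)$. That formula is continuous on $S$, so the family and its invariance extend by density.
\end{proof}

The Fourier coefficients $\hat m_k(\omega)=\int e^{-2\pi ikt/h}dm_\omega$ are leafwise holomorphic. To extend them along a disc, replace $t$ in the exponential by the first component of $k^u_\omega(t,s)$ or $k^s_\omega(t,s)$, and use \eqref{family} and Lemma \ref{measure}. For $k\geq1$ they satisfy \eqref{bound}. By Proposition \ref{decay},
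\[
\theta=t+\sum_{k\ne0}\frac{h\,\hat m_k(\x)}{2\pi ik}\,e^{2\pi ikt/h}
\]
is holomorphic and close to $t$ on a fixed complex domain, and $d\theta=h\,dm_\omega$ on $\Gamma_\omega$. We use $\theta$ in place of $t$. Then $R_h$ and the holonomies are translations on the barrier curves. By the uniqueness property, \eqref{skew} becomes $(\theta,\x)\mapsto(\theta-\tau_h(\x),P_h\x)$, with $\tau_h\to\tau$.

Write $Q(\theta,\x)$ for $\Phi_h\Psi$ in these coordinates. It is holomorphic on $\{|\Im\theta|<\epsilon\}\times\N$, with $\epsilon$ and $\N$ fixed. By \eqref{deck}, for $\x$ near $\Lambda_0$,
\begin{equation}\label{Q}
Q(\theta+h,\x)=FQ(\theta,\x),\qquad Q(\theta,\x)=Q(\theta-\tau_h(\x),P_h\x).
\end{equation}

\subsection{Continuation in complex time}

Let $v(\x)<0$ be the infimum of the numbers $y$ such that $Q$ extends holomorphically to the product of $\{y<\Im\theta<\epsilon\}$ and a neighborhood of $\x$. This function is upper semicontinuous. The following is Bremermann's theorem on semitubes \cite{Bre}. We include a short proof by Gaussian approximation, as in \cite{BTr}.

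\begin{lemma}
On each component of $\N$, $v$ is plurisubharmonic or identically $-\infty$.
\end{lemma}

\begin{proof}
$Q$ is holomorphic on $\mathcal D=\{v(\x)<\Im\theta<\epsilon\}$. The functions
\[
Q_n(\theta,\x)=\sqrt{n/\pi}\int_{-L}^LQ(s,\x)e^{-n(\theta-s)^2}ds
\]
are holomorphic on $\C\times\N$. Given a compact subset of $\mathcal D$, they converge to $Q$ uniformly on it if $L$ is large. To see this, deform the contour to the polygon with vertices $\pm L$ and $\pm L/2+i\Im\theta$.

Take a closed disc in $\N$, contained in a complex line and centered at $\x_0$, and a polynomial $g$ with $v<\Im g<0$ on its boundary. For $s\in\R$ and $0\le l\le1$, the discs $\x\mapsto(s+lg(\x),\x)$ have their boundaries in $\mathcal D$. So do their small translates, uniformly in $s$ and $l$. By the maximum principle, for $s$ in a bounded set and $L$ large, the $Q_n$ converge on all these discs. Hence $v(\x_0)\le\Im g(\x_0)$. This gives the sub-mean value inequality.
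\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $v(\x(\bar0))=-\infty$, then $Q(\cdot,\x(\bar0))$ extends to the lower half-plane and, by reflection, to $\C$. It is nonconstant, and periodic by \eqref{Q}. This contradicts Lemma \ref{entire}. So the maximum $v_*$ of $v$ on $\x(S)$ is finite. Let it be attained at $\x(\omega_h)$, and pass to a subsequence along which $\omega_h$ converges.

The second relation in \eqref{Q} gives $v=v\circ P_h+\Im\tau_h$ on a fixed neighborhood of $\Lambda_0$. By the identity principle, $P_h^{-1}$ maps unstable discs into unstable discs. It contracts them, since $P_h$ is close to $P$. On the unstable disc through $\x(\omega)$, iterate backward and use upper semicontinuity. This yields
\[
v\le v_*+\Im\vartheta^u,\qquad\vartheta^u(\x)=-\sum_{k\ge1}\bigl[\tau_h(P_h^{-k}\x)-\tau_h(P_h^{-k}\x(\omega))\bigr].
\]
On the stable disc, in the same way,
\[
v\le v_*+\Im\vartheta^s,\qquad\vartheta^s(\x)=\sum_{k\ge0}\bigl[\tau_h(P_h^{k}\x)-\tau_h(P_h^{k}\x(\omega))\bigr].
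\]
The increments of $\vartheta^u$ and $\vartheta^s$ are exactly the translations in $\theta$ effected by the holonomies.

Apply Corollary \ref{closing} to $v-v_*$. The holonomy around every quadrilateral within a fixed distance $r'$ of $\x(\omega_h)$ is the identity on the barrier curve, with $\theta\in\R$. Letting $h\to0$ and using (L2), we find that $\Delta(E_0)=0$ for all quadrilaterals near $\lim\omega_h$. This contradicts Lemma \ref{temporal}.
\end{proof}

\section{Examples}

\subsection{Polynomial potentials}

Let $V$ have degree $d\ge3$ and a leading form with no repeated complex linear factor. The gradient of that form vanishes only at the origin of $\C^2$. Hence $|\nabla V(q)|\ge c|q|^{d-1}-C$, and $V$ is admissible.

Suppose in addition that $V$ is homogeneous and that there is a transverse homoclinic orbit to a hyperbolic periodic orbit at one positive energy. By scaling, every compact interval in $(0,\infty)$ is chaotic. So, for any $K$ and all sufficiently small steps, the energy of some numerical orbit changes by a factor greater than $K$.

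\subsection{The H\'enon--Heiles system}

Let
\[
V=\tfrac12(q_1^2+q_2^2)+q_1^2q_2-\tfrac13q_2^3 .
\]

\begin{corollary}\label{HH}
There are $1/6<E_1<E_2$ and a bounded set $\mathcal U\subset\R^4$ such that every splitting method for this system, for every sufficiently small step, has an orbit segment in $\mathcal U$ connecting $\{H<E_1\}$ with $\{H>E_2\}$.
\end{corollary}

\begin{proof}
The leading form $q_2(q_1^2-q_2^2/3)$ is square-free, so we only need a chaotic interval. With $x=q_1$ and $y=q_2-1$ the equations are
\[
\ddot x=-3x-2xy,\qquad\ddot y=y+y^2-x^2 .
\]
The origin is a saddle-center of energy $1/6$, with the homoclinic loop $x=0$, $y=-\frac32\operatorname{sech}^2(t/2)$. The normal variational equation along the loop is
\[
\ddot\xi+\bigl(3-3\operatorname{sech}^2(t/2)\bigr)\xi=0 .
\]
This is a P\"oschl--Teller barrier, whose reflection coefficient is not zero. Under that condition, every sufficiently small Lyapunov orbit of the saddle-center has transverse homoclinic orbits, by Lerman \cite{Le} and Grotta Ragazzo \cite{GR}.

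The Lyapunov orbit of amplitude $\varepsilon$ has energy $\frac16+\frac32\varepsilon^2+O(\varepsilon^4)$ and is given by
\[
x=\varepsilon\cos\varpi t+O(\varepsilon^3),\quad y=\varepsilon^2\bigl(\tfrac12+\tfrac1{26}\cos2\varpi t\bigr)+O(\varepsilon^4),\quad\varpi^2=3+\tfrac{27}{26}\varepsilon^2+O(\varepsilon^4).
\]
Its variational equations are $\ddot\xi=-(3+2y)\xi-2x\eta$ and $\ddot\eta=(1+2y)\eta-2x\xi$. To leading order the unstable solution is $\eta=e^t$, $\xi=\varepsilon e^t\Re(ce^{i\varpi t})$, with $c=-2/(1+2i\sqrt3)$. Averaging the second equation shows that the Floquet exponent $\nu$ satisfies
\[
\nu^2=1+(1-\Re c)\varepsilon^2+O(\varepsilon^4)=1+\tfrac{15}{13}\varepsilon^2+O(\varepsilon^4).
\]
Thus $T=2\pi/\varpi$ and
\[
\log\lambda=\frac{2\pi\nu}{\varpi}=\frac{2\pi}{\sqrt3}\Bigl(1+\frac{21}{52}\varepsilon^2+O(\varepsilon^4)\Bigr)
\]
have nonzero derivatives with respect to $E$ for small $\varepsilon>0$. Every energy slightly above $1/6$ therefore lies in the interior of a chaotic interval.
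\end{proof}

The conditions of Definition \ref{chaotic} persist if a small positive multiple of $q_1^4+q_2^4$ is added to $V$. The new potential is admissible, so drift also occurs for systems all of whose energy levels are compact.

\subsection{Coupled rotors}

On the torus, let $V=a\cos q_1+b\cos q_2+c\cos(q_1-q_2)$ with $abc\ne0$. The absolute values of any two of $a\sin q_1$, $b\sin q_2$ and $c\sin(q_1-q_2)$ differ by at most $2|\nabla V|$. If $L$ is the largest of $|\Im q_1|$, $|\Im q_2|$ and $|\Im(q_1-q_2)|$, then the smallest is at most $L/2$. So $|\nabla V|\ge C^{-1}e^L-Ce^{L/2}$, and $V$ is admissible. Theorem \ref{main} applies on every chaotic interval.

\subsection{Invariant planes and Lie groupoids}

Suppose that a potential on $\R^n$ has its gradient tangent to some plane at the points of that plane, as happens on the fixed plane of a group of orthogonal symmetries. Splitting methods preserve the corresponding four-dimensional subspace. If the restricted system satisfies the hypotheses of Theorem \ref{main}, the full system has drifting orbits.

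Theorem \ref{rigid} does not require a splitting method or a cotangent bundle. The Hamiltonian evolution operator of a regular discrete Lagrangian on a Lie groupoid is a Poisson map \cite{MMM}. The theorem applies to an analytic and consistent family of such operators on any invariant four-dimensional symplectic leaf that carries a chaotic interval. The discrete heavy top of \cite{MMM} has invariant leaves of this dimension, the levels of the vertical angular momentum.

\section{Conclusions and outlook}

For admissible potentials with two degrees of freedom, a horseshoe satisfying Definition \ref{chaotic} is enough to make every splitting method drift, by an amount that does not decrease with the step. The drifting initial conditions form an open set. For time-symmetric methods such as St\"ormer--Verlet, reversing the momenta shows that both gain and loss of energy occur. The time restriction in backward error analysis therefore cannot be removed, even for the H\'enon--Heiles system.

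The argument is qualitative. Backward error analysis shows that the drift takes a time at least $e^{c/h}$, and we obtain no upper bound for this time and no lower bound for the measure of the drifting set. We also leave open whether the second alternative of Theorem \ref{rigid} can be excluded for implicit methods, which are not entire maps, and whether the results extend to horseshoes with several expanding directions.

\end{document}
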